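\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{examp}[thm]{Example}
\newtheorem{problem}{Problem}

\newcommand{\MO}{\mathord{\mathrm{MO}}}
\newcommand{\Sub}{\mathord{\mathrm{Sub}}}
\newcommand{\BSub}{\mathord{\mathrm{BSub}}}
\newcommand{\oml}{\textsc{oml}}
\newcommand{\nor}{\mathbin{|}}
\newcommand{\pf}{\noindent {\bf Proof. }}
\newcommand{\epf}{$\Box$\vspace{2ex}}

\begin{document}

\title{Subalgebras of Free Orthomodular Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Higman \cite{Higman}, the finitely generated subgroups of finitely presented groups are the recursively presented ones. We prove the same for orthomodular lattices, and find that here the ambient algebra needs no relations at all. A finitely generated orthomodular lattice embeds into an interval of the free orthomodular lattice on three generators iff it is recursively presented. It is a subalgebra of a free orthomodular lattice iff, in addition, it has a two-element quotient. The main tool is an extension in which given automorphisms become composites of Sasaki projections. Our constructions preserve finiteness, and we deduce that the equations valid in all finite orthomodular lattices are not recursively enumerable.
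\end{abstract}

\maketitle

\section{Introduction}

Finitely generated Boolean algebras are finite, and Gr\"atzer, Koh and Makkai \cite{Gratzer} characterized the subalgebra lattices of Boolean algebras through the finite intervals lying beneath their compact elements. Harding and Navara \cite{HN}, extending work of Sachs \cite{Sachs}, proved that an orthomodular lattice (abbreviated: \oml) $L$ can be recovered from its lattice of subalgebras $\Sub(L)$, and also from its poset of Boolean subalgebras $\BSub(L)$. They asked which lattices and posets occur. For the posets there is now an answer in the wider setting of orthoalgebras \cite{HHLN}.

For $\Sub(L)$ one would first like to know the compact elements, that is, the finitely generated subalgebras of $L$. These have been obscure even when $L$ is free. Write $F_n$ for the free \oml\ on $n$ generators. Then $F_2$ has 96 elements, $F_3$ is infinite \cite{BK}, and Harding \cite{Harding3} proved that $F_3$ contains the free \oml\ on countably many generators. He points out there that no description of the subalgebras of free \oml s is available. The surveys \cite{BHsurvey,HW} give the history of problems on free \oml s, and Bruns and Roddy \cite{BR} treat the related question of projectivity in varieties with finiteness conditions.

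Here we describe the finitely generated subalgebras completely. There are two evident restrictions on such a subalgebra: the equations satisfied by its generators are recursively enumerable, and it has a homomorphism onto the two-element Boolean algebra $2$. Theorem~\ref{thm:main} says there are no others, and that the second restriction disappears if we embed into an interval $[0,c]$ of $F_3$. So every property that passes to subalgebras and intervals, and fails in some recursively presented \oml, fails in $F_3$. As special cases, $L\times 2$ is a subalgebra of $F_3$ for every finite \oml\ $L$, and every recursively presented lattice is a sublattice of $F_3$. This is far from the behavior of free lattices, whose finite sublattices are severely restricted \cite{Nation}. The theorem includes the orthomodular version of Higman's embedding theorem \cite{Higman}: a finitely generated \oml\ is a subalgebra of a finitely presented one iff it is recursively presented.

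Higman's proof rests on amalgamated products and HNN extensions, and \oml s do not have the amalgamation property \cite{BHamal}. Our substitute is a construction, built on one of Kalmbach \cite{Kal77}, that makes arbitrary automorphisms of an \oml\ into composites of Sasaki projections of a larger one. A second construction produces a term by which any finite set of relations can be imposed inside a free \oml. Both preserve finiteness, and from this we obtain that the equational theory of finite \oml s has no recursive axiomatization. The closest earlier results on this point are those of Sherif \cite{Sherif}, that the first-order theory of finite \oml s is undecidable, and of Herrmann \cite{Herrmann}, that the equational theory of finite modular lattices is undecidable.

Section~2 collects facts about Sasaki projections. Sections~3 and~4 contain the two constructions, and Section~5 the embedding theorems. Finite \oml s are the subject of Section~6, and we end with some open problems. Standard facts on \oml s that we use without proof are in \cite{Kalmbach}, and those on groups are in \cite{LS}.

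\section{Basic observations on Sasaki projections}

All \oml s have $0\neq 1$, and we write $a\perp b$ for $a\leq b'$. By an \emph{interval} of an \oml\ we mean a set $[0,c]$ with $c\neq 0$, made into an \oml\ with the orthocomplementation $a\mapsto c\wedge a'$. The elements commuting with $c$ form a subalgebra, and $a\mapsto a\wedge c$ is a homomorphism from it onto $[0,c]$. Since $s=t$ holds iff $(s\vee t)\wedge(s\wedge t)'=0$, a finite set of equations is equivalent to one of the form $r=0$. To check that an ortholattice is orthomodular, we use the following equivalent of the orthomodular law.
\begin{enumerate}
\item[(O)] If $p<q$, then some non-zero element beneath $q$ is orthogonal to $p$.
\end{enumerate}

The \emph{Sasaki projection} onto $a$ is the map $\varphi_a(y)=a\wedge(a'\vee y)$. Thus $\varphi_a(y)$ is the orthocomplement, relative to $a$, of the largest element beneath $a$ that is orthogonal to $y$. This map preserves joins, fixes the elements beneath $a$, and sends those beneath $a'$ to $0$. We have $\varphi_a(y)\perp z$ iff $y\perp\varphi_a(z)$. Elements $a,b$ commute iff $\varphi_a(b)\leq b$, and then $\varphi_a\varphi_b=\varphi_{a\wedge b}$. If $a,y\leq c$, then $\varphi_a(y)$ may equally be computed in the interval $[0,c]$.

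\begin{defn}
A Sasaki word is a composite $\Psi=\varphi_{p_k}\cdots\varphi_{p_0}$, given together with its list of coefficients $p_0,\ldots,p_k$. We put $\Psi^*=\varphi_{p_0}\cdots\varphi_{p_k}$. If $p_0=p_k=c$, we say $\Psi$ is based at $c$.
\end{defn}

Sasaki words belong to the Baer $*$-semigroup of Foulis \cite{Foulis}. They preserve joins, and $\Psi(y)\perp z$ iff $y\perp\Psi^*(z)$.

\begin{examp}\label{ex:hilbert}{\em
Let $u$ be a unitary operator on a Hilbert space $\mathcal H$. Among the closed subspaces of $\mathcal H\oplus\mathcal H$, let $c=\mathcal H\oplus 0$, let $p$ be the graph of $u$, and let $q$ be the diagonal. The word $\varphi_c\varphi_q\varphi_{c'}\varphi_p\varphi_c$ is based at $c$ and takes $X\oplus 0$ to $u[X]\oplus 0$. So it induces on $[0,c]$ the automorphism given by $u$.
}
\end{examp}

\begin{lemma}\label{lem:three}
If $a\perp b$, then $\varphi_{a\vee b}(y)\vee\varphi_b(y)=\varphi_a(y)\vee\varphi_b(y)$ for all $y$.
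\end{lemma}

\pf Replacing $y$ by $\varphi_{a\vee b}(y)$ and working beneath $a\vee b$, we may assume $b=a'$. Let $e=(y\vee a)\wedge(y\vee a')$. As $y\vee a$ commutes with $y$ and $a'$, the Foulis--Holland theorem gives $y\vee\varphi_{a'}(y)=e$. As $e$ commutes with $a$, also $e=(e\wedge a)\vee(e\wedge a')=\varphi_a(y)\vee\varphi_{a'}(y)$. \epf

The next lemma shows how finitely many equations can control a map on infinitely many elements.

\begin{lemma}\label{lem:regular}
Let $L$ be an \oml\ and let $\Theta\colon L\to L$ preserve $\vee$, $0$ and $1$. Call $a$ regular for $\Theta$ if $\Theta(a)\perp\Theta(a')$.
\begin{enumerate}
\item The regular elements form a subalgebra, on which $\Theta$ is a homomorphism.
\item If $\Theta(p)=p$ and $\Theta(p')=p'$, then $\Theta\varphi_p=\varphi_p\Theta$.
\end{enumerate}
\end{lemma}

\pf The regular elements include $0$ and are closed under $'$. If $a,b$ are regular, then $\Theta(a'\wedge b')$ is orthogonal to $\Theta(a)$ and $\Theta(b)$, hence to $\Theta(a\vee b)$. So $a\vee b$ is regular. For regular $a$, the orthogonal elements $\Theta(a),\Theta(a')$ have join $1$, so $\Theta(a')=\Theta(a)'$. This gives (1). For (2), apply $\varphi_p\Theta$ to the equation $y\vee\varphi_{p'}(y)=\varphi_p(y)\vee\varphi_{p'}(y)$ of Lemma~\ref{lem:three}. Since $\Theta\varphi_{p'}(y)\leq p'$ and $\Theta\varphi_p(y)\leq p$, the result is $\varphi_p\Theta(y)=\Theta\varphi_p(y)$. $\Box$

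\section{Automorphisms as Sasaki words}

We now do for an arbitrary \oml\ what Example~\ref{ex:hilbert} does for Hilbert space. For ortholattices, Goldstern \cite{Goldstern} has interpolated arbitrary functions by polynomials over an extension. Here the extension must be orthomodular, and the polynomials must be of a kind that preserves joins in every \oml. We start with a way to join \oml s along a graph.

\begin{lemma}\label{lem:glue}
Suppose a finite simple graph has no cycles of length 3 or 4, and an \oml\ $L_v$ is given for each vertex $v$. For each edge $uv$ let a relation $\perp$ between $L_u$ and $L_v$, written in either order, be given such that:
\begin{enumerate}
\item For each element of one of $L_u,L_v$, the elements of the other that are related to it form a principal ideal.
\item If $a_1,a_2\in L_u$ and $b_1,b_2\in L_v$ satisfy $a_1\perp a_2$, $b_1\perp b_2$, $a_1\perp b_2$ and $a_2\perp b_1$, then $a_1\perp b_1$ or $a_2\perp b_2$.
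\end{enumerate}
Then there is an \oml\ $M$ having each $L_v$ as an interval $[0,1_v]$, whose orthogonality extends the given relations. Any family of automorphisms of the $L_v$ that preserves the given relations in both directions extends to an automorphism of $M$. If each $L_v$ is finite, so is $M$.
\end{lemma}

\pf For distinct non-adjacent $u,v$ and $a\in L_u$, $b\in L_v$, let $a\perp b$ mean that $a=0$ or $b=0$. Now $\perp$ is defined between $L_u$ and $L_v$ for all $u,v$, including $u=v$, and always has property (1). In the product lattice $\Pi=\prod_v L_v$, put $f\perp g$ if $f_u\perp g_v$ for all $u,v$. By (1), the elements orthogonal to $f$ form a principal ideal of $\Pi$, whose largest element we call $f^\perp$. Set
\[ S=\{f\in\Pi : f_u\perp f_v \mbox{ whenever } u\neq v\}. \]
By (1), $S$ is a down-set of $\Pi$, and $f\vee g\in S$ whenever $f,g\in S$ and $f\perp g$.
\vspace{2ex}

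\noindent {\bf Claim } If $f\in\Pi-S$, then $f^\perp\in S$.
\vspace{2ex}

\pf Suppose $g=f^\perp$ is not in $S$. Take $u\neq v$ with $f_u\not\perp f_v$, and $w\neq z$ with $g_w\not\perp g_z$. These four elements are non-zero, and $f\perp g$, so each of $u,v$ is equal or adjacent to each of $w,z$. If $\{u,v\}$ and $\{w,z\}$ are disjoint we get a cycle of length 4, and if they share exactly one vertex we get a cycle of length 3. So they are the same edge, and $f_u,g_u,f_v,g_v$ violate (2). \epf

Let $M$ consist of $S$ and a disjoint copy $\{f^\circ:f\in S\}$ of $S$. Order $S$ as in $\Pi$, let no $f^\circ$ lie beneath an element of $S$, and put
\[ f\leq g^\circ \mbox{ iff } f\perp g,\qquad\qquad f^\circ\leq g^\circ \mbox{ iff } g\leq f. \]
This is a poset with bounds $0$ and $0^\circ$, and exchanging $f$ with $f^\circ$ reverses the order. Let $f,g\in S$. Using the operations of $\Pi$, the join of $f$ and $g$ in $M$ is $f\vee g$ if this is in $S$. Otherwise $f,g$ have no upper bound in $S$, and by the Claim their join is $((f\vee g)^\perp)^\circ$. The join of $f$ and $g^\circ$ is $(g\wedge f^\perp)^\circ$, and that of $f^\circ$ and $g^\circ$ is $(f\wedge g)^\circ$. As $f\wedge f^\perp=0$, we see that $M$ is an ortholattice.

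We check (O). If $f<g$ in $S$, the element $r$ with $r_v=g_v\wedge f_v'$ is non-zero and beneath $g$, and $r\perp f$ because $g\in S$. The same $r$ serves for $g^\circ<f^\circ$. If $f<g^\circ$, then $f\vee g\in S$ and $(f\vee g)^\circ$ serves. So $M$ is an \oml. We identify $L_v$ with the elements of $\Pi$ that vanish off $v$, all of which lie in $S$. The remaining statements are clear from the construction. \epf

We recall Kalmbach's \oml\ $K(A)$ of a bounded lattice $A$ \cite{Kal77}, in the form given in \cite{Harding91}. Its elements are the chains $k=\{k_1<\cdots<k_{2n}\}$ in $A$ of even size, including the empty chain. We have $k\leq l$ iff each $[k_{2i-1},k_{2i}]$ is contained in some $[l_{2j-1},l_{2j}]$, and $k'$ is the symmetric difference of $k$ with $\{0,1\}$. For $a\leq b$ let $\langle a,b\rangle$ be the chain $\{a<b\}$, or the empty chain if $a=b$. Then $a\mapsto\langle 0,a\rangle$ is a lattice embedding and $\langle 0,a\rangle'=\langle a,1\rangle$. With the conventions $\max\emptyset=0$ and $\min\emptyset=1$,
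\begin{equation}\label{eq:kal}
\max k\leq a \mbox{ iff } k\leq\langle 0,a\rangle,\qquad\qquad a\leq\min k \mbox{ iff } k\leq\langle a,1\rangle.
\end{equation}
If $k\perp l$, then $k\cup l$ is a chain. So $\max k,\max l$ are comparable, as are $\min k,\min l$.

\begin{thm}\label{thm:auto}
Let $\alpha_1,\ldots,\alpha_m$ be automorphisms of an \oml\ $A$. There is an \oml\ $A^+$ having $A$ as an interval $[0,c]$, and there are Sasaki words $\Psi_1,\ldots,\Psi_m$ based at $c$, each with seven coefficients, such that $\Psi_i$ agrees with $\alpha_i$ on $A$ and $\Psi_i^*$ agrees with $\alpha_i^{-1}$ on $A$. Each automorphism of $A$ that commutes with all the $\alpha_i$ extends to an automorphism of $A^+$ fixing all the coefficients. If $A$ is finite, so is $A^+$.
\end{thm}

\pf Take $m$ hexagons that share one vertex $v_0$ and are otherwise disjoint. List the vertices of the $i$th as $v_0,v_1,\ldots,v_6=v_0$. Place $A$ at the even vertices and $K(A)$ at the odd ones. For $a\in A$ and $k\in K(A)$, let $a\perp k$ mean
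\[
\begin{array}{ll}
\max k\leq a' & \mbox{on the edges } v_0v_1,\ v_2v_3,\ v_4v_5,\\
a\leq\min k & \mbox{on the edges } v_1v_2,\ v_3v_4,\\
a\leq\alpha_i(\min k)\quad & \mbox{on the edge } v_5v_6.
\end{array}
\]
Condition (1) of Lemma~\ref{lem:glue} follows from (\ref{eq:kal}). For condition (2), let $k_1\perp k_2$, $a_1\perp k_2$ and $a_2\perp k_1$. By the comparabilities just noted, one of the ideals $\{a:a\perp k_1\}$ and $\{a:a\perp k_2\}$ of $A$ contains the other. So $a_1\perp k_1$ or $a_2\perp k_2$.

Let $A^+$ be the resulting \oml, $c=1_{v_0}$, and let $\Psi_i$ have coefficients $1_{v_0},\ldots,1_{v_6}$. For $a$ at an even vertex, the largest element orthogonal to $a$ at the next vertex is $\langle 0,a'\rangle$, so the Sasaki projection of $a$ there is $\langle a',1\rangle$. The largest element orthogonal to this at the following vertex is $a'$, or $\alpha_i(a')$ if that vertex is $v_6$. So the next projection is $a$, or $\alpha_i(a)$ respectively. Thus $\Psi_i(a)=\alpha_i(a)$. For $a,b\in A$ we have $a\perp\Psi_i^*(b)$ iff $\alpha_i(a)\perp b$ iff $a\perp\alpha_i^{-1}(b)$, so $\Psi_i^*(b)=\alpha_i^{-1}(b)$. Finally, an automorphism of $A$ acts also on $K(A)$, and if it commutes with the $\alpha_i$ it preserves the three relations above in both directions. \epf

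Applying this theorem twice lets us impose the relations of a group. Let $\Gamma$ be a finitely presented group. Fix a finite alphabet $\Sigma$, made up of pairs of formally inverse letters, and a finite set $R$ of words such that $\Gamma$ is presented as a monoid by the relations $r=1$ for $r\in R$. Given maps $U_s$ for $s\in\Sigma$ and a word $w=s_1\cdots s_k$, we write $U_w$ for $U_{s_1}\cdots U_{s_k}$.

\begin{defn}
A $\Gamma$-system in an \oml\ consists of elements $\delta\leq c\leq d$ and, for $s\in\Sigma$, Sasaki words $U_s$ based at $c$ and $V_s$ based at $d$, each with seven coefficients beneath $d$, such that $U_{s^{-1}}=U_s^*$, $V_{s^{-1}}=V_s^*$, and:
\begin{enumerate}
\item $U_s(c)=c$ and $U_s(\delta)=V_s(\delta)$ for $s\in\Sigma$.
\item $V_s(p)=p$ and $V_s(d\wedge p')=d\wedge p'$ for $s,t\in\Sigma$ and each coefficient $p$ of $U_t$.
\item $U_r(\delta)=\delta$ for $r\in R$.
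\end{enumerate}
\end{defn}

This is a finite set of equations in finitely many elements. As $c$ is a coefficient of $U_t$, both $U_s$ and $V_s$ map $[0,c]$ to itself and fix $c$.

\begin{lemma}\label{lem:orbit}
In a $\Gamma$-system, $U_w(\delta)$ depends only on the element $\gamma\in\Gamma$ represented by $w$. Writing it as $\delta_\gamma$, we have $U_s(\delta_\gamma)=\delta_{s\gamma}$ and $V_s(\delta_\gamma)=\delta_{\gamma s}$.
\end{lemma}

\pf By Lemma~\ref{lem:regular}(2), applied in $[0,d]$, each $V_s$ commutes with each $U_t$ on $[0,d]$. So $V_sU_w(\delta)=U_wV_s(\delta)=U_{ws}(\delta)$. For $r\in R$ and $w=s_1\cdots s_k$ this gives
\[ U_{rw}(\delta)=V_{s_k}\cdots V_{s_1}U_r(\delta)=V_{s_k}\cdots V_{s_1}(\delta)=U_w(\delta). \]
Hence $U_{vrw}(\delta)=U_{vw}(\delta)$ for all words $v,w$, and the result follows. \epf

\begin{lemma}\label{lem:model}
Let $L$ be an \oml\ and $Q$ a quotient group of $\Gamma$. There is an \oml\ with a $\Gamma$-system in which $[0,c]$ is the power $L^Q$, the element $\delta$ is the characteristic function of the identity of $Q$, and
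\[ (U_sf)(s\gamma)=f(\gamma)=(V_sf)(\gamma s)\qquad\mbox{for } f\in L^Q,\ \gamma\in Q. \]
This \oml\ is finite if $L$ and $Q$ are.
\end{lemma}

\pf Let $A=L^Q$ and choose one letter $s$ from each inverse pair. Theorem~\ref{thm:auto}, applied to the left translations of $A$ by these letters, gives $A^+$ and the words $U_s$. Right translations commute with left ones, so they extend to automorphisms of $A^+$ fixing the coefficients of the $U_s$. Apply Theorem~\ref{thm:auto} to these extensions. This gives an \oml\ with $A^+$ as an interval $[0,d]$, and the words $V_s$. The conditions of a $\Gamma$-system are immediate. $\Box$

\section{A term for commuting upper bounds}

To impose a relation $r(x_1,\ldots,x_n)=0$, it is enough to find an element above $r$ that commutes with the $x_i$, and pass to the interval beneath its orthocomplement. In this section we find a term giving such an element, and one that is not too large. The strategy of forcing relations by terms inside a free algebra was used by Freese \cite{Freese} for modular lattices, with different means. For elements $a,x,b,k$ of an \oml, put $h=x'\wedge k$ and $\bar h=x'\wedge h'$, and define
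\[ \varepsilon(a,x,b,k)=\varphi_a\varphi_{h'}(b)\vee\varphi_a\varphi_{\bar h'}(b). \]

\begin{lemma}\label{lem:ineq}
Every \oml\ satisfies $\varphi_a\varphi_x\varphi_b(y)\leq\varphi_a\varphi_b(y)\vee\varepsilon(a,x,b,k)$.
\end{lemma}

\pf Let $z=\varphi_b(y)$. As $x\perp\bar h$ and $x\vee\bar h=h'$, two uses of Lemma~\ref{lem:three} give
\[ \varphi_x(z)\leq\varphi_{h'}(z)\vee\varphi_{\bar h}(z)\leq\varphi_{h'}(z)\vee z\vee\varphi_{\bar h'}(z). \]
Now apply $\varphi_a$ and use $z\leq b$. \epf

We will make $\varepsilon$ vanish by attaching seven blocks. They form the configuration of Kochen and Specker \cite{KS} that is often called the Specker bug. The two steps are variants of the one-point extension of Bruns and Kalmbach \cite{BK} and of Greechie's pasting \cite{Greechie}. We give proofs because we need to know which joins are preserved.

\begin{lemma}\label{lem:split}
Let $L$ be an \oml\ and $0<x<1$. Then $L$ is a subalgebra of an \oml, finite if $L$ is, in which $x'$ is the join of two new orthogonal atoms $h,\bar h$. Each atom of $L$ other than $x'$ remains an atom. If $a\in L$ and $a\not\leq x$, then $a$ is orthogonal to neither of $h,\bar h$, and $a\vee h=a\vee\bar h=a\vee x'$.
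\end{lemma}

\pf Add elements $h_t,\bar h_t$ for each $t\leq x$. For $a\in L$ put $a\leq h_t$ iff $a\leq t$, and $h_t\leq a$ iff $x'\vee t\leq a$, and put $h_s\leq h_t$ iff $s\leq t$. Use the same rules for the $\bar h_t$, and make $h_s,\bar h_t$ incomparable. Since $x'\not\leq x$, no element of $L$ lies between two new elements, and we have a poset. Exchanging $h_t$ with $\bar h_{x\wedge t'}$ extends $'$ to an order-reversing involution. Joins in $L$ are unchanged, and up to symmetry the others are
\[
h_s\vee h_t=h_{s\vee t},\qquad h_s\vee\bar h_t=x'\vee s\vee t,\qquad
a\vee h_t=\begin{cases} h_{a\vee t} & \mbox{if } a\leq x,\\ a\vee x'\vee t & \mbox{otherwise.}\end{cases}
\]
So we have an ortholattice. For (O), use $h_0$ when $a<h_t$, use $\bar h_0$ when $h_t<a$, and use $t\wedge s'$ when $h_s<h_t$. Then $h=h_0$ and $\bar h=\bar h_0$ have the stated properties. \epf

\begin{lemma}\label{lem:tripod}
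Let $h,a,b$ be distinct, pairwise non-orthogonal atoms of an \oml\ $L$, none a coatom, with $h\vee a=h\vee b=1$. Adding eight elements to $L$ gives an \oml\ in which $\varphi_{h'}(b)\perp a$. The order and orthocomplementation of $L$ are unchanged, its atoms remain atoms, and its binary joins other than $h\vee a$ and $h\vee b$ are preserved.
\end{lemma}

\pf Add atoms $u,v,s,t$ and coatoms $u',v',s',t'$. Put $m<n'$ whenever $m,n$ are distinct members of one of the triples
\[ \{a,u,s\},\qquad\{h,u,v\},\qquad\{b,v,t\}. \]
None of $h',a',b'$ is an atom, so we have a poset with an order-reversing involution, in which the atoms of $L$ remain atoms. The orthogonality graph on the seven displayed atoms is the union of these three triangles, and has no cycle of length 4.

We show that incomparable elements $p,q$ have a join. If one is a new coatom, the join is $1$. If both lie in $L$, they acquire a new upper bound only when $\{p,q\}$ is $\{h,a\}$ or $\{h,b\}$. The upper bounds are then $u',1$ or $v',1$ respectively.

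It remains to treat a new atom $p$ and an element $q$ that is not a new coatom. An upper bound other than $1$ has the form $m'$, where $m$ shares a triple with $p$. Suppose $m_1',m_2'$ are two distinct such bounds. If one of $m_1,m_2$ is new, then $q$ is among the seven atoms and $p,m_1,q,m_2$ is a cycle of length 4. If both lie in $L$, then either $p=u$ and they are $h,a$, or $p=v$ and they are $h,b$. As $q'\neq 1$ lies above both, we get $q=p$. Neither is possible, so $p,q$ have at most one upper bound besides $1$, and their join exists.

We thus have an ortholattice. For a new comparability $m<n'$, the third member of the triple verifies (O), and the other cases are trivial or hold in $L$. Finally $\varphi_{h'}(b)=h'\wedge v'=u$, which is orthogonal to $a$. \epf

\begin{lemma}\label{lem:bug}
Let $L$ be an \oml, $0<x<1$, and let $a,b$ be distinct non-orthogonal atoms that are not coatoms, with $a,b\not\leq x$ and $a\vee x'=b\vee x'=1$. Then $L$ is a subalgebra of an \oml, finite if $L$ is, in which $\varepsilon(a,x,b,k)=0$ for some $k$. Each atom of $L$ other than $x'$ remains an atom.
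\end{lemma}

\pf The hypotheses give $a,b\neq x'$. Apply Lemma~\ref{lem:split}, then Lemma~\ref{lem:tripod} to $h,a,b$, and then Lemma~\ref{lem:tripod} to $\bar h,a,b$. As $h,\bar h\notin L$, no join in $L$ is changed, and $h\vee\bar h$ remains $x'$. The last step preserves the joins $h\vee b=v'$ and $h\vee v=u'$ made in the previous one, so $\varphi_{h'}(b)$ and $\varphi_{\bar h'}(b)$ are both orthogonal to $a$. Take $k=h$. \epf

\begin{thm}\label{thm:term}
For each list of variables $\mathbf x=x_1,\ldots,x_n$ there is a term $\pi(\mathbf x,y,\mathbf z)$, with finitely many further variables $y,\mathbf z$, such that:
\begin{enumerate}
\item In every \oml, $\pi(\mathbf x,y,\mathbf z)$ lies above $y$ and commutes with each $x_i$.
\item For any elements $\mathbf a=a_1,\ldots,a_n$ of an \oml\ $L$, there is an \oml\ $M$ having $L$ as a subalgebra, and finite if $L$ is, with $\pi(\mathbf a,0,\mathbf b)=0$ for some $\mathbf b$ in $M$.
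\end{enumerate}
\end{thm}

\pf Put $x*w=\varphi_x(w)\vee(x'\wedge w')$. In $2$ this is the biconditional, and for the generators $x,w$ of $\MO_2$ it equals $x$. Since $F_2=\MO_2\times 2^4$, every \oml\ satisfies $(x*w)*w=x$. Take a new variable $w$ and let $X$ be the list of terms $w,x_1*w,\ldots,x_n*w$. An element commuting with these commutes with each $x_i$.

For $i=1,2,3$ take new variables $p_i,q_i$, and let $B_i$ consist of the terms $p_i$, $p_i'\wedge q_i$ and $p_i'\wedge(p_i'\wedge q_i)'$. Their values are pairwise orthogonal with join $1$. Call a triple of terms $(a,x,b)$ \emph{admissible} if $a\in B_i$, $b\in B_j$ and $x\in X\cup B_l$, where $\{i,j,l\}=\{1,2,3\}$. Let $e$ be the join of the terms $\varepsilon(a,x,b,k)$ over all admissible triples, with a new variable $k$ for each triple. Let $\mathbf z$ list all these new variables, and set
\[ D_i(y)=\bigvee_{a\in B_i}\varphi_a(y),\qquad\qquad \pi=D_1D_2(y\vee e). \]

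Evaluate the variables in any \oml. Each $D_i$ preserves joins, and $t\leq D_i(t)$ for all $t$ by Lemma~\ref{lem:three}. So $\pi\geq y\vee e$. For $t\geq e$, $\{i,j,l\}=\{1,2,3\}$ and $x\in X$, Lemma~\ref{lem:ineq} gives
\[ D_iD_lD_j(t)\leq D_iD_j(t)\qquad\mbox{and}\qquad D_1\varphi_xD_2(t)\leq D_1D_2(t). \]
Using the first inequality three times, we have on the elements above $e$ that
\[ D_1D_2D_1D_2\leq D_1D_2D_3D_1D_2\leq D_1D_3D_1D_2\leq D_1D_3D_2\leq D_1D_2. \]
Hence $\varphi_x(\pi)\leq D_1\varphi_xD_2(\pi)\leq D_1D_2(\pi)\leq\pi$ for $x\in X$. So $\pi$ commutes with the members of $X$, proving (1).

For (2), form the horizontal sum of $L$, a 4-element Boolean algebra and three 8-element Boolean algebras. Evaluate $x_i$ as $a_i$, and $w$ as an atom of the 4-element summand. Evaluate $p_i,q_i$ so that $B_i$ gives the atoms of the $i$th 8-element summand. Now $a_i*w$ equals $w$ if $a_i=1$, equals $w'$ if $a_i=0$, and equals $a_i$ otherwise. So each admissible triple evaluates to elements different from $0,1$ in three different summands, and satisfies the hypotheses of Lemma~\ref{lem:bug}. Apply that lemma to the triples in turn. The element $x'$ is never one of the nine atoms given by the $B_i$, so these remain atoms, and the other hypotheses pass to extensions. In the final \oml\ we can evaluate the variables $k$ so that $e=0$. Then $\pi=0$ when $y=0$. $\Box$

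\section{Main results}

Call an \oml\ \emph{recursively presented} if it is generated by a finite or infinite sequence of elements, and the equations that this sequence satisfies form a recursively enumerable set. It is equivalent to ask for a recursively enumerable set of defining relations. If such an \oml\ is finitely generated, any finite generating sequence will do. The same terminology applies to lattices and groups. We use Higman's theorem \cite{Higman} that every finitely generated, recursively presented group is a subgroup of a finitely presented group.

The idea of the next proof is to store all the elements of $L$ as the values of one element $f$ of a power of $L$, so that a single equation about $f$ holds the whole operation table. Storing a sequence in one element of a power, and recovering it by translations, is a device of Neumann and Neumann \cite{NN} for groups.

\begin{thm}\label{thm:higman}
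Every recursively presented \oml\ $L$ embeds into an interval of a finitely presented \oml.
\end{thm}

\pf We first reduce to the finitely generated case. Let $a_0,a_1,\ldots$ be a generating sequence as in the definition. By Theorem~\ref{thm:auto}, the left shift of $A=L^{\mathbb Z}$ is given by a Sasaki word $\Psi$ of $A^+$. Choose $f\in A$ with $f(m)=a_m$ for $m\geq 0$, and let $\delta$ be the characteristic function of $\{0\}$. Then $[0,\delta]\cong L$, with $\delta\wedge\Psi^m(f)$ corresponding to $a_m$. Present an \oml\ $L_1$ by generators for $f$, $\delta$ and the coefficients of $\Psi$, with relations saying that the $\delta\wedge\Psi^m(f)$ satisfy in $[0,\delta]$ the equations that the $a_m$ satisfy in $L$. This $L_1$ is finitely generated and recursively presented. There is a homomorphism from $L$ into its interval $[0,\delta]$, which is one-one because its composite with the natural map $L_1\to A^+$ is.

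So assume $L$ is generated by $\mathbf a=a_1,\ldots,a_n$ with $n\geq 1$. All ortholattice operations can be written with $x\nor y=x'\wedge y'$, and for the rest of the proof a term is an expression built from $x_1,\ldots,x_n$ by this operation. Fix a computable sequence of terms $t_0,t_1,\ldots$ such that every ordered pair of terms occurs as some $(t_{3k},t_{3k+1})$, and $t_{3k+2}=t_{3k}\nor t_{3k+1}$ for all $k$.
\vspace{2ex}

\noindent {\bf Claim 1 } There are a finitely presented group $\Gamma$, a finitely generated subgroup $H$, and $z,u\in\Gamma$ such that the elements $g_m=z^muz^{-m}$ satisfy $g_mH=g_lH$ iff $t_m(\mathbf a)=t_l(\mathbf a)$.
\vspace{2ex}

\pf Let $G$ be the free group on $z,u$, and let $H_0$ be generated by the $g_m^{-1}g_l$ with $t_m(\mathbf a)=t_l(\mathbf a)$. The $g_m$ freely generate a subgroup of $G$. Map this subgroup to the free abelian group on the set $L$ by sending $g_m$ to $t_m(\mathbf a)$. The kernel contains $H_0$, so $g_m^{-1}g_l\in H_0$ iff $t_m(\mathbf a)=t_l(\mathbf a)$. The HNN extension of $G$ by a letter $y$ that commutes with $H_0$ is recursively presented, so is a subgroup of a finitely presented group $\Gamma$. By Britton's lemma, $H=y^{-1}Gy$ satisfies $H\cap G=H_0$. \epf

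Choose the alphabet $\Sigma$ for $\Gamma$ to contain $z$ and a set $\Sigma_H$ of generators of $H$ closed under inverses. In any $\Gamma$-system put $T=U_zV_{z^{-1}}$, so $T(\delta_\gamma)=\delta_{z\gamma z^{-1}}$ by Lemma~\ref{lem:orbit}. Let $P$ be the \oml\ presented by the elements and equations of a $\Gamma$-system, further generators $x_1,\ldots,x_n,f,e$ beneath $c$, and the finitely many relations below. From here on, $'$ and $\nor$ are computed in $[0,c]$.
\begin{enumerate}
\item[(P1)] Each $x_i$ commutes with $\delta$, and $x_i,x_i'$ are fixed by $T$ and by all $V_s$.
\item[(P2)] $f$ and $f'$ are fixed by $V_s$ for $s\in\Sigma_H$.
\item[(P3)] $T(f')=T(f)'$ and $T^2(f')=T^2(f)'$.
\item[(P4)] $\delta_{g_2}\leq e$ and $T^3(e)\leq e$.
\item[(P5)] $e$ commutes with $f$, and $e\wedge f=e\wedge(T^2(f)\nor T(f))$.
\item[(P6)] For each $i$, and one chosen $m$ with $t_m=x_i$, the element $\delta_{g_m}$ commutes with $f$ and $f\wedge\delta_{g_m}=x_i\wedge\delta_{g_m}$.
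\end{enumerate}
\vspace{1ex}

\noindent {\bf Claim 2 } These relations can be satisfied in the \oml\ $M$ given by Lemma~\ref{lem:model} for $L$ and $Q=\Gamma$, with $x_i$ the constant function $a_i$.
\vspace{2ex}

\pf Let $f\in L^\Gamma$ have value $t_m(\mathbf a)$ on the coset $g_mH$ for each $m\geq 0$, and value $0$ elsewhere. This is well defined by Claim~1. Let $e$ be the characteristic function of $\{g_{3k+2}:k\geq 0\}$. The maps $V_s$ and $T$ act on $L^\Gamma$ as automorphisms that permute the coordinates, and characteristic functions are central in $L^\Gamma$. So only the equation in (P5) needs comment. At $g_{3k+2}$ the functions $T^2(f)$, $T(f)$ and $f$ have the values $t_{3k}(\mathbf a)$, $t_{3k+1}(\mathbf a)$ and $t_{3k+2}(\mathbf a)$, as required. \epf

We now work in the interval $[0,c]$ of $P$. For $\gamma\in\Gamma$, write $p\equiv_\gamma q$ if $\delta_\gamma$ commutes with $p$ and $q$, and $p\wedge\delta_\gamma=q\wedge\delta_\gamma$. This is a congruence on the subalgebra of elements commuting with $\delta_\gamma$.
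\vspace{2ex}

\noindent {\bf Claim 3 } Suppose $p\equiv_\gamma q$. If $p,q$ are regular for $V_s$, then $V_s(p)\equiv_{\gamma s}V_s(q)$. If they are regular for $T$, then $T(p)\equiv_{z\gamma z^{-1}}T(q)$.
\vspace{2ex}

\pf Let $\Theta$ be $V_s$ or $T$. It maps $[0,c]$ to itself and preserves $\vee$, $0$ and $c$. Lemma~\ref{lem:orbit} gives $\Theta^*\Theta(\delta_\gamma)=\delta_\gamma$. This is orthogonal to $\delta_\gamma'$, so $\Theta(\delta_\gamma)\perp\Theta(\delta_\gamma')$, and $\delta_\gamma$ is regular for $\Theta$. By Lemma~\ref{lem:regular}(1), $\Theta$ is a homomorphism on a subalgebra containing $p,q,\delta_\gamma$, and the claim follows. \epf

By (P1) and Lemma~\ref{lem:regular}(1), each $t(\mathbf x)$ is regular for, and fixed by, $T$ and every $V_s$. As $t(\mathbf x)$ commutes with $\delta$, Claim~3 shows that it commutes with every $\delta_\gamma$. By (P2), $f$ is regular for $V_s$ when $s\in\Sigma_H$. By (P3), $f$ and $T(f)$ are regular for $T$.
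\vspace{2ex}

\noindent {\bf Claim 4 } If $t$ is a term and $t(\mathbf a)=t_m(\mathbf a)$, then $f\equiv_{g_m}t(\mathbf x)$.
\vspace{2ex}

\pf For a given $t$ it suffices to prove this for one such $m$. Indeed, if $l$ is another, then $g_l\in g_mH$, and we pass from $g_m$ to $g_l$ by Claim~3 using maps $V_s$ with $s\in\Sigma_H$, which fix $f$ and $t(\mathbf x)$.

We use induction on $t$. Variables are covered by (P6). Otherwise $t$ is the term $t_{3k}\nor t_{3k+1}=t_{3k+2}$ for some $k$. The inductive hypothesis gives $f\equiv_{g_{3k}}t_{3k}(\mathbf x)$ and $f\equiv_{g_{3k+1}}t_{3k+1}(\mathbf x)$. Put $\gamma=g_{3k+2}$. By Claim~3,
\[ T^2(f)\equiv_\gamma t_{3k}(\mathbf x)\qquad\mbox{and}\qquad T(f)\equiv_\gamma t_{3k+1}(\mathbf x), \]
so $T^2(f)\nor T(f)\equiv_\gamma t(\mathbf x)$. By (P4), $\delta_\gamma=T^{3k}(\delta_{g_2})\leq e$. Hence $e\equiv_\gamma c$ and $e'\wedge f\equiv_\gamma 0$. Now (P5) gives $e\wedge f\equiv_\gamma t(\mathbf x)$, and then $f=(e\wedge f)\vee(e'\wedge f)\equiv_\gamma t(\mathbf x)$. \epf

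Suppose $r,t$ are terms with $r(\mathbf a)=t(\mathbf a)$, and choose $m$ with $t_m=t$. By Claim~4, $r(\mathbf x)\equiv_{g_m}f\equiv_{g_m}t(\mathbf x)$. Applying Claim~3 to $r(\mathbf x),t(\mathbf x)$ along a word for $g_m^{-1}$, we get $r(\mathbf x)\wedge\delta=t(\mathbf x)\wedge\delta$. So $t(\mathbf a)\mapsto t(\mathbf x)\wedge\delta$ is a well-defined homomorphism from $L$ into the interval $[0,\delta]$ of $P$. The homomorphism $P\to M$ provided by Claim~2 takes $t(\mathbf x)\wedge\delta$ to a function whose value at the identity is $t(\mathbf a)$. So our homomorphism is one-one. \epf

\begin{thm}\label{thm:free}
Every finitely presented \oml\ $P$ embeds into an interval of a finitely generated free \oml.
\end{thm}

\pf Let $P$ be presented by generators $\mathbf a$ and a relation $r(\mathbf a)=0$. Take the term $\pi$ of Theorem~\ref{thm:term}, let $F$ be free on $\mathbf x,\mathbf z$, and put $c=\pi(\mathbf x,r(\mathbf x),\mathbf z)'$. By part (2) of that theorem, there is a homomorphism $\eta$ from $F$ to an extension $M$ of $P$ with $\eta(x_i)=a_i$ and $\eta(c)=1$. In particular $c\neq 0$, and $\eta$ restricts to a homomorphism $[0,c]\to M$. By part (1), $c$ commutes with the $x_i$ and $r(\mathbf x)\wedge c=0$. So the elements $x_i\wedge c$ satisfy $r=0$ in $[0,c]$, and $a_i\mapsto x_i\wedge c$ extends to a homomorphism $P\to[0,c]$. Its composite with $\eta$ is the inclusion of $P$ in $M$, so it is one-one. \epf

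To put these results in final form we use two published theorems. The first, due to Harding \cite{Harding3}, is that every $F_n$ is isomorphic to a subalgebra of $F_3$. The second, due to Bruns and Harding \cite{BHamal}, is that two \oml s with a common Boolean subalgebra can be embedded into one \oml\ by maps that agree on this subalgebra.

\begin{thm}\label{thm:main}
For a finitely generated \oml\ $L$, the following are equivalent:
\begin{enumerate}
\item $L$ is recursively presented.
\item $L$ embeds into an interval of $F_3$.
\item $L$ embeds into a finitely presented \oml.
\end{enumerate}
Further, $L$ embeds into a free \oml\ iff it is recursively presented and has a homomorphism onto $2$, and in this case it embeds into $F_3$.
\end{thm}

\pf Theorems~\ref{thm:higman} and~\ref{thm:free}, with Harding's theorem, give $(1)\Rightarrow(2)$. For $(2)\Rightarrow(3)$, let $j\colon L\to[0,c]$ be an embedding. If $c=1$ we are done. Otherwise take two copies of $F_3$, with corresponding $c_1,j_1$ and $c_2,j_2$, and let $P$ be presented by their six generators and the relation $c_1=c_2'$. By amalgamation over a 4-element Boolean algebra, both copies embed into $P$. Then $a\mapsto j_1(a)\vee j_2(a)$ embeds $L$ into the subalgebra $[0,c_1]\times[0,c_1']$ of $P$. For $(3)\Rightarrow(1)$, the consequences of a finite presentation can be effectively listed, hence so can the equations satisfied by any finitely many elements.

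A finitely generated subalgebra of a free \oml\ lies in some $F_n$, so is recursively presented. Every free \oml\ maps onto $2$, hence so do its subalgebras. Conversely, let $j\colon L\to[0,c]$ be as in (2) and let $\chi\colon L\to 2$ be a homomorphism. Sending $a$ to $j(a)$ if $\chi(a)=0$, and to $j(a)\vee c'$ if $\chi(a)=1$, embeds $L$ into $F_3$. \epf

\begin{rmk}\label{rmk:countable}
Finite generation was used only to show that being recursively presented is necessary. So every recursively presented \oml\ embeds into an interval of $F_3$, and into $F_3$ itself if it maps onto $2$. For instance, an interval of $F_3$ contains the \oml\ of subspaces of $\mathbb Q^n$, for any given $n\geq 1$.
\end{rmk}

\begin{coro}
Up to isomorphism, the finite subalgebras of $F_3$ are $2$ and the products $L\times 2$ with $L$ a finite \oml.
\end{coro}

\pf A finite \oml\ is recursively presented, and each of its quotients is a direct factor. \epf

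\begin{coro}
Every recursively presented lattice is isomorphic to a sublattice of $F_3$, and every finitely generated sublattice of $F_3$ is recursively presented.
\end{coro}

\pf A lattice is a sublattice of an \oml, by adjoining bounds and applying Kalmbach's construction. So it embeds into the \oml\ presented by the same generators and relations, and Remark~\ref{rmk:countable} applies. The second statement follows as in $(3)\Rightarrow(1)$ above. \epf

\begin{rmk}
Theorem~\ref{thm:main} identifies the lattices that lie beneath the compact elements of $\Sub(F_3)$, and so play the part that dual partition lattices play in \cite{Gratzer}. They are the $\Sub(L)$ where $L$ is finitely generated, recursively presented, and maps onto $2$. By \cite{HN}, non-isomorphic $L$ give non-isomorphic lattices.
\end{rmk}

\section{Implications for finite orthomodular lattices}

So far we have not used that the constructions preserve finiteness. Slobodskoi \cite{Slob} showed that there is a finitely presented group $\Gamma$ for which no algorithm decides whether a word is trivial in every finite quotient of $\Gamma$; see \cite{BW} for this form of the statement. The same result underlies Herrmann's theorem \cite{Herrmann} on finite modular lattices.

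\begin{thm}\label{thm:finite}
For some $n$, the set of equations in $n$ variables that hold in all finite \oml s is not recursively enumerable. So the equational theory of finite \oml s is undecidable and has no recursive axiomatization.
\end{thm}

\pf Let $\Gamma$ be Slobodskoi's group. Let $r(\mathbf x)=0$ say that $\mathbf x$ lists the elements of a $\Gamma$-system. For a word $w$ over $\Sigma$, let $t_w(\mathbf x)=0$ say that $U_w(\delta)=\delta$. We claim that $w$ is trivial in every finite quotient of $\Gamma$ iff all finite \oml s satisfy
\begin{equation}\label{eq:finite}
t_w(\mathbf x)\leq\pi(\mathbf x,r(\mathbf x),\mathbf z).
\end{equation}

Suppose $w$ is non-trivial in a finite quotient $Q$. Lemma~\ref{lem:model}, with $L=2$, gives elements $\mathbf a$ of a finite \oml\ with $r(\mathbf a)=0$ and $t_w(\mathbf a)\neq 0$. By Theorem~\ref{thm:term}(2), the inequality (\ref{eq:finite}) fails in a finite extension.

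Suppose $w$ is trivial in every finite quotient. Evaluate the variables in a finite \oml, and let $b$ be the orthocomplement of the right side of (\ref{eq:finite}). We may assume $b\neq 0$. By Theorem~\ref{thm:term}(1), the elements $x_i\wedge b$ form a $\Gamma$-system in $[0,b]$. By Lemma~\ref{lem:orbit}, its maps $U_s$ define an action of $\Gamma$ on the finite set $\{\delta_\gamma:\gamma\in\Gamma\}$. So $w$ acts trivially, which gives $t_w(\mathbf x)\wedge b=0$. As $t_w(\mathbf x)$ commutes with $b$, we have $t_w(\mathbf x)\leq b'$. This proves the claim.

The inequality (\ref{eq:finite}) can be written as an equation, computable from $w$, whose variables do not depend on $w$. So validity in all finite \oml s is undecidable for equations in these variables. Those that fail in some finite \oml\ can be effectively listed, so those that hold cannot. $\Box$

\section{Conclusions}

The question of \cite{HN}, to characterize $\Sub(L)$ order-theoretically for arbitrary $L$, is not settled by these results. They also raise some further questions.

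\begin{problem}
Describe the subalgebras of free \oml s that are not finitely generated.
\end{problem}

By Remark~\ref{rmk:countable}, the countable ones are the \oml s that map onto $2$ and embed into a recursively presented \oml. An intrinsic condition would be preferable, and our methods say nothing about the uncountable case.

\begin{problem}
Does every finitely generated \oml\ with solvable word problem embed into a finitely presented simple \oml?
\end{problem}

This is the orthomodular form of the Boone--Higman problem for groups. Theorem~\ref{thm:higman} imposes all the relations of $L$, but leaves the rest of the ambient algebra largely undetermined.

\begin{problem}
Which finite \oml s are retracts of free \oml s?
\end{problem}

In Theorem~\ref{thm:free} the map $\eta$ has its values in an extension of $P$, so it need not provide a retraction. Related results are in \cite{BR}.

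\begin{problem}
Can $n$ be taken to be 3 in Theorem~\ref{thm:finite}?
\end{problem}

It cannot be 2, since $F_2$ is finite. A positive answer would follow from a version of the embedding in \cite{Harding3} that preserves finiteness and is given by fixed terms.

\end{document}
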